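\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\DeclareMathOperator{\scl}{scl}
\DeclareMathOperator{\rot}{rot}
\DeclareMathOperator{\area}{area}

\begin{document}

\title[Knot groups without generalized torsion]{Knot groups and hyperbolic 3-manifold groups without generalized torsion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The positivity of the Conway polynomial prevents the group of a non-trivial positive knot, and of its generalizations, from being bi-orderable. Motegi and Teragaito conjectured that in a 3-manifold group such a failure is always caused by a generalized torsion element.

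We disprove this for knot groups. For each $m\geq 1$ we construct a genus one knot with Conway polynomial $1+mz^2$, strongly quasipositive for large $m$, whose group is not bi-orderable and has no generalized torsion. We also disprove it for closed hyperbolic 3-manifolds. This follows from a sharp gap theorem: in a closed manifold of curvature at most $-1$ and systole at least $6$, every non-trivial element of the fundamental group has stable commutator length at least $\frac12$.
\end{abstract}
\maketitle

\tableofcontents

\section{Introduction}

\subsection{Background and motivation}

A group is \emph{bi-orderable} if it has a total order invariant under left and right multiplication. An element $g\neq 1$ is a \emph{generalized torsion element} if
\begin{equation}\label{eqn:gt}
(h_1gh_1^{-1})(h_2gh_2^{-1})\cdots(h_ngh_n^{-1})=1
\end{equation}
for some $n\geq 1$ and some elements $h_i$. A bi-orderable group has no such element.

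Ito and Stoimenow \cite{IS} proved that the Conway polynomial of a weakly successively almost positive knot $K$ has degree $2g(K)$ and positive coefficients. Combining this with a criterion of Ito \cite{Ito}, they concluded that the group of such a knot, if the knot is non-trivial, is not bi-orderable. As they recall in \cite[Section 3]{IS}, successively almost positive diagrams first arose in the search for generalized torsion. Their argument gives no relation of the form \eqref{eqn:gt}, but the following conjecture predicts one.

\begin{conjecture}[Motegi--Teragaito \cite{MT}]\label{conj:MT}
A 3-manifold group which is not bi-orderable has a generalized torsion element.
\end{conjecture}

The subject began with knot groups. Naylor and Rolfsen \cite{NR} found generalized torsion for torus knots and for $5_2$, and Teragaito \cite{Te} found it for the twist knots with Conway polynomial $1+mz^2$, $m\geq 1$. The conjecture holds for closed geometric manifolds which are not hyperbolic \cite{MT}. Cai and Clay \cite{CC} showed that it fails for a closed toroidal manifold. To our knowledge it has remained open both for knot groups and for hyperbolic manifolds.

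The aim of this paper is to settle these two cases.

\subsection{Organization of the paper and summary of results}

Our first result shows that the Conway polynomial can obstruct bi-orders when there is no generalized torsion.

\begin{theorem}\label{thm:knot}
For every integer $m\geq 1$ there is a genus one knot $K_m\subset S^3$ with $\nabla_{K_m}(z)=1+mz^2$, whose group is not bi-orderable and has no generalized torsion element. For large $m$ the knot $K_m$ is strongly quasipositive.
\end{theorem}

The second result concerns the stable commutator length $\scl$. Recall that the \emph{systole} of a closed Riemannian manifold is the length of a shortest non-contractible loop.

\begin{theorem}\label{thm:gap}
Let $M$ be a closed Riemannian manifold with sectional curvature at most $-1$ and systole at least $6$. Then $\scl(g)\geq\frac12$ for every non-trivial $g\in\pi_1(M)$, and $\pi_1(M)$ has no generalized torsion element.
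\end{theorem}

The constant $\frac12$ is optimal, because every commutator has $\scl\leq\frac12$. Some condition on the systole is needed, since there are closed hyperbolic 3-manifolds with generalized torsion \cite{MT}.

\begin{corollary}\label{cor:hyperbolic}
There are infinitely many closed hyperbolic 3-manifolds whose groups are not bi-orderable and have no generalized torsion element. There are also infinite hyperbolic groups with property (T) and no generalized torsion element.
\end{corollary}

The gap $\frac12$ was proved for free groups by Duncan and Howie \cite{DH}, and for right-angled Artin groups by Heuer \cite{He}. It passes to their subgroups, but all of these groups are bi-orderable. For closed hyperbolic manifolds and hyperbolic groups, Calegari \cite{Ca} and Calegari--Fujiwara \cite{CF} proved that there is a positive gap; the lower bound in \cite{CF} for long elements tends to $\frac1{12}$. The use of $\scl$ to restrict generalized torsion is due to Ito, Motegi and Teragaito \cite{IMT}. That a large injectivity radius can substitute for an order is an idea of Delzant \cite{De} and Bowditch \cite{Bo}, who applied it to unique products.

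In Section \ref{sec:preparation} we fix terminology and give a counting lemma for surfaces, which is used in the proofs of both theorems. Section \ref{sec:gap} proves Theorem \ref{thm:gap} and Corollary \ref{cor:hyperbolic}.

Section \ref{sec:tori} treats manifolds glued along tori. The criteria there are versions of results of Chen--Heuer \cite{CH} and Cai--Clay \cite{CC}. The main difficulty in Theorem \ref{thm:knot} is to meet these criteria inside $S^3$. Section \ref{sec:pieces} constructs a companion and a pattern for this purpose, and Section \ref{sec:knot} assembles them.

Our knots are satellites, and we do not decide the conjecture for hyperbolic knots or for positive knots. These problems are listed in Section \ref{sec:questions}.

\section{Preparation}\label{sec:preparation}

\subsection{Orders and cones}

We use two known criteria.

\begin{theorem}[Perron--Rolfsen \cite{PR}]\label{thm:PR}
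The group of a fibered link in $S^3$ is bi-orderable if all roots of its one-variable Alexander polynomial are real and positive.
\end{theorem}

\begin{theorem}[Ito \cite{Ito}]\label{thm:Ito}
Let $K$ be a non-trivial knot with $\deg\nabla_K=2g(K)$. If its group is bi-orderable, then its Alexander polynomial has a positive real root.
\end{theorem}

\begin{definition}
A \emph{cone} in a group is a subset, possibly empty, which is closed under products and conjugation and does not contain $1$.
\end{definition}

For a subset $A$ of a group, $N(A)$ denotes the set of non-empty products of conjugates of elements of $A$. Thus $g\neq1$ is a generalized torsion element if and only if $N(g)$ is not a cone. This holds for $g$ if and only if it holds for $g^{-1}$.

\subsection{Admissible surfaces}

Let $\gamma:\R/\ell\Z\to X$ be a loop representing $g\in\pi_1(X)$. An \emph{admissible surface} is a compact oriented surface $S$ with maps
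\[ f:S\to X,\qquad \theta:\partial S\to\R/\ell\Z,\qquad f|_{\partial S}=\gamma\circ\theta. \]
Its \emph{degree} $n(S)$ is the total degree of $\theta$. Let $\chi^-(S)$ be the sum of $\max\{0,-\chi\}$ over the components of $S$. Then
\[ \scl(g)=\inf\frac{\chi^-(S)}{2n(S)}, \]
the infimum being over admissible surfaces of positive degree \cite[Chapter 2]{scl}. It is $\infty$ if there are none.

The relation \eqref{eqn:gt} gives a connected planar admissible surface with $n$ boundary components, each of degree one. It satisfies
\begin{equation}\label{eqn:planar}
-\chi(S)=n-2<n=n(S).
\end{equation}
In particular a generalized torsion element has $\scl<\frac12$.

A properly embedded arc in a surface is \emph{essential} if it is not parallel into the boundary.

\subsection{A counting lemma}

Let $S$ be admissible. Cut $S$ into \emph{pieces} along finitely many disjoint properly embedded arcs and circles. Assume that $\theta$ takes different values at the two ends of each arc.

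The \emph{jump} of an arc $\sigma$, oriented from $p$ to $q$, is the number $j(\sigma)\in(0,\ell)$ congruent to $\theta(p)-\theta(q)$ modulo $\ell$. For a piece $R$ put
\[ w(R)=\frac1\ell\Bigl(\sum_{\sigma\subset\partial R}j(\sigma)-\int_{\partial R\cap\partial S}d\theta\Bigr), \]
where all arcs carry the boundary orientation of $R$. An arc with $R$ on both sides is counted twice.

\begin{lemma}\label{lem:count}
Each $w(R)$ is an integer. If $w(R)\geq\chi(R)$ for every piece, then $-\chi(S)\geq n(S)$.
\end{lemma}

\begin{proof}
Going around a component of $\partial R$, the value of $\theta$ returns to itself in $\R/\ell\Z$. Hence $w(R)\in\Z$.

Let $E$ be the number of arcs. The two orientations of an arc have jumps adding up to $\ell$, so $\sum_R w(R)=E-n(S)$. On the other hand $\sum_R\chi(R)=E+\chi(S)$.
\end{proof}

This is a form of Klyachko's car-crash lemma \cite{Kl}. Such counts were applied to commutator length in free products by Ivanov--Klyachko \cite{IK} and by Chen \cite{Ch}.

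\section{Application of the counting lemma I: negative curvature}\label{sec:gap}

A large systole forces every short arc to have a large jump. The area of a hyperbolic surface bounds the length of its boundary away from the short arcs. We play these two facts against each other.

\begin{proof}[Proof of Theorem \ref{thm:gap}]
The group $\pi_1(M)$ is torsion-free, and every non-trivial element is a power of one which generates the stabilizer of its axis. So we may assume that $g$ is such a generator. Let $\gamma:\R/\ell\Z\to M$ be its closed geodesic, parametrized by arc length. Then $\ell\geq6$, and distinct lifts of $\gamma$ to the universal cover have no common endpoint at infinity.

By the definition of $\scl$ and \eqref{eqn:planar}, it suffices to show $\chi^-(S)\geq n(S)$ for every connected admissible surface. Assume to the contrary that $S$ is a counterexample, and take one with $\chi(S)$ maximal.

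\medskip
\noindent\textit{Step 1: Simplifying the surface.}

Every boundary component has non-zero degree, since otherwise we could cap it off with a disk. A disk or an annulus has degree $0$, because no two different powers of $g$ are conjugate. Thus $\chi(S)<0$.

Call a proper arc $\sigma$ from $p$ to $q$ \emph{removable} if $f\circ\sigma$ is homotopic, relative to its endpoints, to $\gamma\circ\delta$ for a path $\delta$ in $\R/\ell\Z$ from $\theta(p)$ to $\theta(q)$. Suppose that an essential embedded arc is removable. After a homotopy we can cut along it, and we obtain an admissible surface of the same degree with smaller $\chi^-$. One of its components is a counterexample with larger Euler characteristic. Hence
\begin{equation}\label{eqn:removable}
\text{no essential embedded arc of $S$ is removable.}
\end{equation}

\medskip
\noindent\textit{Step 2: A hyperbolic metric on the surface.}

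We use Thurston's spinning construction (see \cite[Section 3.1]{scl}). Take an ideal triangulation of the interior of $S$, and lift $f$ to the universal covers. Each boundary line of $\widetilde S$ is mapped to a lift of $\gamma$. Send the corresponding ideal vertex to the forward endpoint of this lift. By \eqref{eqn:removable}, the three vertices of a triangle go to distinct points, so they span a geodesic ideal triangle in $\widetilde M$.

Fill it by a $1$-Lipschitz map from the ideal triangle of $\mathbb H^2$, isometric on each side, and do so equivariantly. In constant curvature $-1$ this is the totally geodesic triangle. In general, apply Reshetnyak's majorization theorem \cite{Re} to finite triangles converging to the ideal one, and take a limit by the Arzel\`a--Ascoli theorem.

Gluing these triangles gives a hyperbolic metric on the interior of $S$. Around a boundary component of degree $d$, the horocycles fail to close up by the distance $|d|\ell\neq0$. So the completion is a hyperbolic structure on $S$ with geodesic boundary, and the edges spiral to the boundary while their images spiral to $\gamma$.

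Therefore, after a homotopy through admissible maps, $f$ is $1$-Lipschitz and $\theta$ is a local isometry. Property \eqref{eqn:removable} is unaffected.

\medskip
\noindent\textit{Step 3: Short arcs have large jumps.}

Let $\sigma$ be an essential embedded arc of length at most $4$. Close up $f\circ\sigma$ by any path along $\gamma$ between the $\theta$-values of its ends. By \eqref{eqn:removable} the resulting loop is not contractible, so the added path has length at least $6-4=2$. Thus the two values are different, and for either orientation
\begin{equation}\label{eqn:jump}
j(\sigma)\geq2.
\end{equation}

\medskip
\noindent\textit{Step 4: Cutting along short arcs.}

Let $r:S\to\R$ be the distance to $\partial S$, and let $\Xi$ be the set of points having more than one shortest path to $\partial S$. It is a finite geodesic graph, and $S$ is the union of the perpendicular segments from $\partial S$ to $\Xi$. An interior point $p$ of an edge of $\Xi$ is the end of exactly two such segments. They form an embedded arc $\sigma_p$ of length $2r(p)$. This arc is essential, since in $\widetilde S$ the two segments end on different boundary lines.

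Fix $r_0<2$ with $\sinh r_0>\pi$, which is not the value of $r$ at a vertex of $\Xi$. This is possible as $\sinh2>3.6$. There are finitely many $p\in\Xi$ with $r(p)=r_0$, and we cut $S$ along the arcs $\sigma_p$ for all of them. We also cut along finitely many arcs $\sigma_p$ with $r(p)<r_0$, placed so densely that each piece $R$ is of one of the following two types.
\begin{itemize}
\item[(a)] $R$ is a disk, and $\partial R\cap\partial S$ has length less than $2$.
\item[(b)] $r\geq r_0$ on $R\cap\Xi$.
\end{itemize}
All the arcs satisfy \eqref{eqn:jump}.

Let $a$ be the number of arcs in $\partial R$, and $b$ the length of $\partial R\cap\partial S$. Since $\theta$ is a local isometry,
\begin{equation}\label{eqn:w}
\ell\,w(R)\geq2a-b.
\end{equation}
In type (a) we have $a\geq1$, so $w(R)>0$. Being an integer, $w(R)\geq1=\chi(R)$.

In type (b), $R$ contains an embedded open collar of width $r_0$ along $\partial R\cap\partial S$. Its area is $b\sinh r_0>\pi b$. Each arc contributes to $\partial R$ two right angles and one further corner of exterior angle less than $\pi$. By the Gauss--Bonnet formula,
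\[ \pi b<\area(R)\leq2\pi a-2\pi\chi(R). \]
Together with \eqref{eqn:w} this gives $\ell\,w(R)>2\chi(R)$. If $\chi(R)=1$, then $w(R)\geq1$ by integrality. If $\chi(R)\leq0$, then $w(R)>2\chi(R)/\ell\geq\chi(R)$.

By Lemma \ref{lem:count} we conclude $-\chi(S)\geq n(S)$, a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:hyperbolic}]
By Calegari--Dunfield \cite{CD} and Boston--Ellenberg \cite{BE}, there are closed hyperbolic rational homology 3-spheres of arbitrarily large systole. A non-trivial finitely generated bi-orderable group maps onto $\Z$, so their groups are not bi-orderable. Once the systole is at least $6$, Theorem \ref{thm:gap} applies.

A cocompact lattice in $Sp(n,1)$, $n\geq2$, has property (T) and is residually finite. Hence it has a torsion-free subgroup of finite index whose quotient of the quaternionic hyperbolic space, normalized to have curvature at most $-1$, has systole at least $6$. This gives the second assertion.
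\end{proof}

\section{Application of the counting lemma II: gluing along tori}\label{sec:tori}

In this section $X$ is a compact connected oriented 3-manifold, divided by disjoint incompressible separating tori into submanifolds $X_i$. We write $G_i=\pi_1(X_i)$. For each of the tori $T\subset\partial X_i$, we regard $\pi_1(T)$ as a subgroup of $G_i$. Its intersection with a cone does not depend on base points.

The first proposition is a special case of the gap theorems of Heuer \cite{He} and Chen--Heuer \cite{CH}. We include the short proof.

\begin{proposition}\label{prop:elliptic}
Assume that every $G_i$ is bi-orderable, and that $\pi_1(T)$ is a maximal abelian subgroup of $G_i$ for each of the tori $T\subset\partial X_i$. Then every generalized torsion element of $\pi_1(X)$ is conjugate into some $G_i$.
\end{proposition}

\begin{proof}
We first observe that for $u\in G_i\setminus\pi_1(T)$ and $c_1,\ldots,c_a\in\pi_1(T)$ with $a\geq1$,
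\begin{equation}\label{eqn:rtf}
uc_1\,uc_2\cdots uc_a\neq1.
\end{equation}
Indeed, $u$ fails to commute with some $c\in\pi_1(T)$, and we may choose the bi-order so that $ucu^{-1}>c$. The set $\{v\mid vcv^{-1}>c\}$ is closed under products. It contains each $uc_s$ and does not contain $1$.

Suppose that a generalized torsion element $g$ is not conjugate into any $G_i$. Represent it by a loop $\gamma$ which crosses the tori in the minimal number $\ell\geq2$ of points. Parametrize $\gamma$ by $\R/\ell\Z$ so that these are the integer points.

Take the planar surface of \eqref{eqn:planar}, with $\theta$ a homeomorphism on each boundary component and $f$ transverse to the tori. Cut it along the preimage of the tori. By incompressibility we may redefine $f$ so that no circle of the preimage bounds a disk. At the two ends of an arc of the preimage, the oriented curve $\partial S$ crosses the torus in opposite directions. So $\theta$ takes different values there, and every jump is a positive integer.

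In the boundary of a piece $R$, the arcs alternate with segments of $\partial S$, and along each segment $\theta$ increases by $1$. Hence $w(R)\geq0$, with equality only if all jumps in $\partial R$ equal $1$.

Suppose that $R$ is a disk and $w(R)=0$. Then each jump undoes the preceding segment. So all segments of $\partial R\cap\partial S$ are mapped to one segment of $\gamma$, which has both ends on the same torus $T$. By the minimality of $\ell$, closing up this segment in $T$ gives an element $u\notin\pi_1(T)$. Reading $\partial R$ contradicts \eqref{eqn:rtf}.

Thus $w(R)\geq\chi(R)$ for all pieces, and Lemma \ref{lem:count} contradicts \eqref{eqn:planar}.
\end{proof}

The next notion and proposition follow an idea of Cai and Clay \cite{CC}.

\begin{definition}
A \emph{compatible system} is a choice of cones $P_i\subset G_i$ such that $P_i\cap\pi_1(T)=P_j\cap\pi_1(T)$ whenever $X_i$ and $X_j$ meet along a torus $T$.
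\end{definition}

\begin{proposition}\label{prop:system}
If $g\in P_i$ for a compatible system, then $g$ is not a generalized torsion element of $\pi_1(X)$.
\end{proposition}

\begin{proof}
Otherwise there is a map $f:S\to X$ of a connected planar surface with non-empty boundary, all of whose boundary components represent $g$ in the interior of $X_i$. Choose $f$ transverse to the tori, so that their preimage has the least number of circles.

No circle is mapped to a contractible loop of its torus. For if one is, we cut along it, keep a side which meets $\partial S$, and cap it off by a disk mapped close to the torus. This reduces the number of circles.

Since $S$ is planar, the pieces are the vertices of a tree. Choose a root, and orient each circle as boundary of the adjacent piece nearer to the root. We claim that each circle represents an element of the cones on its two sides.

We argue by induction from the leaves. Let $R$ be a piece other than the root, mapped to $X_j$, and let $c$ be the circle separating it from the root. As $R$ is not a disk, it has further boundary components, and they represent elements of $P_j$. The circle $c$ is a product of conjugates of these, so it lies in $P_j$. By compatibility it also lies in the cone on the other side.

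Finally, the root exhibits $1$ as a non-empty product of elements of a cone. This is a contradiction.
\end{proof}

\section{The companion and the pattern}\label{sec:pieces}

\subsection{A companion with two cones}

We need a bi-orderable knot in which the meridian generates a small cone. We obtain it from a knot with positive monodromy.

\begin{lemma}\label{lem:J0}
There is a fibered knot $J_0$ of genus two whose monodromy is a product of positive Dehn twists, and whose Alexander polynomial has only positive real roots.
\end{lemma}

\begin{proof}
We take the sign convention in which the positive Hopf band has Seifert matrix $(1)$. Plumbing a positive Hopf band along an arc $\sigma$, on the appropriate side, changes a Seifert matrix $V$ into $\left(\begin{smallmatrix}V&v\\0&1\end{smallmatrix}\right)$. Here $v$ lists the intersection numbers of $\sigma$ with the basis curves. We realize in this way the matrix
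\[ V=\begin{pmatrix}1&1&3&5\\0&1&1&3\\0&0&1&5\\0&0&0&1\end{pmatrix},\qquad
V^{-1}=\begin{pmatrix}1&-1&-2&8\\0&1&-1&2\\0&0&1&-5\\0&0&0&1\end{pmatrix}. \]

The upper left $2\times2$ block belongs to the fiber of the positive trefoil. The primitive class $(3,1)$ is represented by an arc in this punctured torus. Plumbing along it gives a torus with two boundary components. The class of one of them is $(1,-3,1)$, which spans the kernel of the intersection form.

The class $(5,3,5)$ takes the value $1$ on $(1,-3,1)$. Every class with this property is represented by an embedded arc joining the two boundary components. Indeed, start from one such arc, and push a boundary component around a suitable loop of the torus. Plumbing along this arc gives the fiber of a genus two knot $J_0$.

The homological monodromy $V^{-1}V^T$ has trace $17$, and $\det(V-V^T)=1$. Hence
\[ \Delta_{J_0}(t)=t^4-17t^3+33t^2-17t+1. \]
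Its roots satisfy $t+t^{-1}=\frac12(17\pm\sqrt{165})>2$, so they are real and positive.
\end{proof}

Let $J=J_0\,\#\,{-J_0}$, where $-J_0$ is the reversed mirror image. Let $\mu_J,\lambda_J$ be the meridian and longitude of $J$.

\begin{proposition}\label{prop:J}
The group of $J$ is bi-orderable. It has cones $P^\lambda$ and $P^\mu$ whose intersections with the peripheral subgroup are
\[ \{\mu_J^x\lambda_J^y\mid y>0\}\qquad\text{and}\qquad\{\mu_J^x\mid x>0\}, \]
respectively.
\end{proposition}

\begin{proof}
Bi-orderability follows from Lemma \ref{lem:J0} and Theorem \ref{thm:PR}.

We recall an action of the group $G$ of any fibered knot of genus $h\geq1$. Give the interior of the fiber a complete hyperbolic metric of finite area. The lifts of the powers of the monodromy give an action of $G$ on the circle at infinity. The meridian $\mu$ and the longitude $\lambda$ both fix a cusp point $\infty$.

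Since $H^2(G;\Z)=0$, this lifts to an action on $\R$ commuting with integer translations. After changing the lift by a homomorphism $G\to\Z$, the meridian fixes the preimages of $\infty$. The translation numbers are then $\rot(\mu)=0$ and $\rot(\lambda)=\pm(2h-1)$, the relative Euler number of the hyperbolic surface. As $\rot$ is a homomorphism on abelian subgroups,
\begin{equation}\label{eqn:rot}
\rot(\mu^x\lambda^y)=y\rot(\lambda),\qquad\rot(\lambda)\neq0.
\end{equation}

Apply this to $J$, and orient $\R$ so that $\rot(\lambda_J)>0$. The elements which move every point strictly to the right form a cone $P^\lambda$. They are exactly the elements of positive translation number, so \eqref{eqn:rot} gives the required intersection.

Put $P^\mu=N(\mu_J)$. It is a cone, as one sees from the abelianization. Suppose $\mu_J^x\lambda_J^y\in P^\mu$. Then $x>0$, and we must show $y=0$.

Abelianizing one summand gives a homomorphism onto the group of the other, which preserves meridian and longitude. So $\mu^x\lambda^y\in N(\mu)$ holds for both $J_0$ and $-J_0$. The peripheral system of $-J_0$ is that of $J_0$ with $\lambda$ inverted. Therefore in the group of $J_0$,
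\[ \mu^x\lambda^y\in N(\mu)\qquad\text{and}\qquad\mu^x\lambda^{-y}\in N(\mu). \]
A product of positive Dehn twists is right-veering \cite{HKM}. This means that in the above action for $J_0$, the meridian moves all points of $\R$ weakly in the same direction. So does every element of $N(\mu)$. Hence $y\rot(\lambda)$ and $-y\rot(\lambda)$ are both non-negative or both non-positive, and $y=0$.
\end{proof}

\subsection{A pattern with a long cusp}

For $k\geq2$, let $E_k=U\cup A$ be the two-bridge link with Conway notation $C(2,2,\ldots,2)$, having $2k-1$ entries. It is hyperbolic, and both components are unknotted. Denote their meridians and longitudes by $\mu_U,\lambda_U,\mu_A,\lambda_A$.

\begin{lemma}\label{lem:E}
The group of $E_k$ is bi-orderable, and $|lk(U,A)|=k$. For large $k$ there is an embedded cusp neighborhood $\mathcal C$ of $A$, on whose boundary every class $\lambda_A^x\mu_A^y$ with $x\neq0$ has length at least $2\pi$.
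\end{lemma}

\begin{proof}
The link bounds a linear plumbing of $2k-1$ Hopf bands of alternating signs, so it is fibered. By the skein relation its Conway polynomial is $\pm p_{2k-1}(z)$, where
\[ p_0=1,\qquad p_1=z,\qquad p_{i+1}=zp_i-p_{i-1}. \]
The linear coefficient is $\pm k$, which gives the linking number. The roots $z=2\cos(i\pi/2k)$ are real. Since $z^2=t-2+t^{-1}$, the Alexander polynomial has only positive real roots, and Theorem \ref{thm:PR} applies.

Futer, Kalfagianni and Purcell \cite{FKP} proved that the boundary area of the maximal cusps of a hyperbolic two-bridge link, taken of equal size, is bounded below by an increasing linear function of the twist number. So the area of $\partial\mathcal C$ tends to infinity with $k$.

Filling along $\mu_A$ gives a solid torus, so $\mu_A$ has length at most $6$ by \cite{Ag,La}. Hence $\lambda_A^x\mu_A^y$ has length at least $|x|\area(\partial\mathcal C)/6$.
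\end{proof}

From now on we fix such a $k$, and orient the components so that $lk(U,A)=k$.

\begin{proposition}\label{prop:Q}
Let $H=\{\lambda_A^x\mu_A^y\mid x>0\}$. Then $Q=N(H)$ is a cone in the group of $E_k$. It meets the peripheral subgroup of $A$ exactly in $H$, and is disjoint from the peripheral subgroup of $U$.
\end{proposition}

\begin{proof}
Put $\overline H=\{\lambda_A^x\mu_A^y\mid x\geq0\}$. If one of the three assertions fails, there is a connected planar surface $S$, mapped to the link exterior with boundary going to the boundary, of the following kind. It has $a\geq1$ boundary components representing elements of $H$. It has at most one further boundary component, called \emph{exceptional}, which represents an element of $\overline H$ or lies on $\partial N(U)$.

Choose $S$ with the least number of boundary components. An exceptional component is then not contractible, since otherwise we could cap it off.

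We claim that no essential embedded arc of $S$ is homotopic, relative to its endpoints, into the boundary of the exterior. Otherwise we cut along it, and find a surface of the same kind with fewer boundary components, as follows.
\begin{itemize}
\item If the arc joins two different components, they merge into one which represents an element of $H$.
\item If the arc joins the exceptional component to itself, $S$ splits into two parts. On $\partial N(U)$ either part will do. On $\partial N(A)$ one of the two new curves lies in $\overline H$, and we keep its part.
\item If the arc joins a non-exceptional component $c$ to itself, $S$ splits into parts $S',S''$ with new curves $c',c''$, where $c=c'c''$. Label them so that $S''$ does not contain the exceptional component. If $c''\in\overline H$, keep $S''$ and regard $c''$ as exceptional. Otherwise $c'\in H$, and we keep $S'$.
\end{itemize}

The link is hyperbolic, so $S$ is not a disk and, by the claim, not an annulus. The claim also allows us to straighten an ideal triangulation of $S$. This gives a complete hyperbolic metric on the interior of $S$, of area at most $2\pi(a-1)$, for which the map is $1$-Lipschitz.

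We now use the usual cusp estimate (compare \cite{Ag}). At each of the $a$ non-exceptional punctures, a small horocycle is mapped into a horospherical torus inside $\mathcal C$. Expand the cusp region bounded by this horocycle by the distance from that torus to $\partial\mathcal C$. The expanded region is mapped into $\mathcal C$. Its area equals the length of its boundary, which is at least $2\pi$ by Lemma \ref{lem:E}.

These $a$ regions have embedded and disjoint interiors. Otherwise a first tangency during the expansion would give an essential embedded arc mapped into $\mathcal C$, contrary to the claim. Therefore $2\pi a\leq2\pi(a-1)$, a contradiction.
\end{proof}

\section{Knots without generalized torsion}\label{sec:knot}

\subsection{The construction}

Identify the solid torus $S^3\setminus N(A)$ with $N(J)$, so that $\lambda_A=\mu_J$ and $\mu_A=\lambda_J$. The curve $U$ becomes a satellite knot $J'$, with meridian $\mu_U$ and longitude $\lambda_U$.

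Let $K_m$ be the Whitehead double of $J'$ with positive clasp and framing $-m$. Its exterior decomposes along incompressible tori as
\[ X=X_1\cup_{T_1}X_2\cup_{T_2}X_3. \]
Here $X_1\subset N(J')$ is homeomorphic to the exterior of the Whitehead link, $X_2$ is the exterior of $E_k$, and $X_3$ is the exterior of $J$.

We write $(x,y)$ for $\mu_U^x\lambda_U^y$ on $T_1$, and for $\mu_J^x\lambda_J^y$ on $T_2$. We use the following homomorphisms to $\Z$.
\begin{itemize}
\item The map $\beta_1:G_1\to H_1(N(J'))$. It equals $y$ on $T_1$.
\item The linking numbers $\alpha_2,\beta_2:G_2\to\Z$ with $U$ and with $A$. The pair $(\alpha_2,\beta_2)$ equals $(x,ky)$ on $T_1$ and $(kx,y)$ on $T_2$.
\item The abelianization $\alpha_3:G_3\to\Z$. It equals $x$ on $T_2$.
\end{itemize}

\begin{lemma}\label{lem:W}
The subset $N(\lambda_U)$ of $G_1$ is a cone, and it meets $\pi_1(T_1)$ in $\{(0,y)\mid y>0\}$.
\end{lemma}

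\begin{proof}
The map $\beta_1$ is positive on $N(\lambda_U)$. So it is a cone, and its elements $(x,y)$ have $y>0$.

The quotient of $G_1$ by the normal closure of $\lambda_U$ is the group of the corresponding double of the unknot. This is a non-trivial twist knot, since $m\neq0$. Killing $\mu_U$ as well gives $\Z$. Hence $\mu_U$ is non-trivial in the twist knot group, and so has infinite order there. It follows that $x=0$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:knot}}

The knot $K_m$ bounds the plumbing of a positive Hopf band and an annulus with core $J'$ and framing $-m$. Thus $\nabla_{K_m}(z)=1+mz^2$ and $g(K_m)=1$. The Alexander polynomial $mt^2-(2m-1)t+m$ has discriminant $1-4m<0$. By Theorem \ref{thm:Ito}, the group of $K_m$ is not bi-orderable.

The annulus is quasipositive when $-m$ is at most the maximal Thurston--Bennequin number of $J'$, and plumbing preserves quasipositivity; see \cite{Ru}. So $K_m$ is strongly quasipositive for large $m$.

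It remains to exclude generalized torsion. The Whitehead link is fibered with Alexander polynomial $(t-1)^3$, so $G_1$ is bi-orderable by Theorem \ref{thm:PR}. So are $G_2$ and $G_3$, by Lemma \ref{lem:E} and Proposition \ref{prop:J}. The peripheral subgroups of hyperbolic links and of non-trivial knots are maximal abelian.

By Propositions \ref{prop:elliptic} and \ref{prop:system}, it therefore suffices to show that every non-trivial element of each $G_i$, or its inverse, belongs to a compatible system.

Fix bi-orders on the three groups with $\mu_U>1$ in $G_1$ and $\lambda_J>1$ in $G_3$. Consider the following four triples of cones.
\begin{align*}
\text{(I)}\quad&P_1=\{\beta_1>0\},\qquad P_2=\{\beta_2>0\},\qquad P_3=P^\lambda.\\[1mm]
\text{(II)}\quad&P_1=\{g>1\mid\beta_1(g)=0\},\qquad P_3=P^\mu,\\
&P_2=\{\alpha_2>0,\ \beta_2=0\}\cup\{g>1\mid\alpha_2(g)=\beta_2(g)=0\}.\\[1mm]
\text{(III)}\quad&P_1=N(\lambda_U),\qquad P_2=\{\alpha_2=0,\ \beta_2>0\},\\
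&P_3=\{g>1\mid\alpha_3(g)=0\}.\\[1mm]
\text{(IV)}\quad&P_1=\emptyset,\qquad P_2=Q,\qquad P_3=\{\alpha_3>0\}.
\end{align*}

Recall that $k>0$. By Propositions \ref{prop:J} and \ref{prop:Q} and Lemma \ref{lem:W}, in each triple the cones on the two sides of a torus meet it in the same set, namely the following one.
\[
\begin{array}{c|c|c}
&\text{on }T_1&\text{on }T_2\\ \hline
\text{(I)}&y>0&y>0\\
\text{(II)}&x>0,\ y=0&x>0,\ y=0\\
\text{(III)}&x=0,\ y>0&x=0,\ y>0\\
\text{(IV)}&\emptyset&x>0
\end{array}
\]
So all four are compatible systems.

Up to inversion, every non-trivial element of $G_1$ or $G_2$ occurs in (I) or (II), and every non-trivial element of $G_3$ occurs in (III) or (IV). This completes the proof. \qed

\begin{remark}
A bi-order of $\pi_1(X)$ would give a single compatible system containing, up to inversion, all non-trivial elements of all three groups. To exclude generalized torsion we may choose the system separately for each element. The long cusp of $X_2$ makes this freedom usable: it keeps the cone (IV) from reaching $X_1$.
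\end{remark}

\section{Questions and problems}\label{sec:questions}

By Theorem \ref{thm:knot}, the properties of the Conway polynomial which give non-bi-orderability in \cite{IS} do not imply the existence of generalized torsion, even for strongly quasipositive knots. A positive answer to the next question would have to use more.

\begin{question}
Does the group of every non-trivial positive knot, or of every non-trivial weakly successively almost positive knot, have a generalized torsion element?
\end{question}

The knots $K_m$ are satellites of winding number zero, and the manifolds of Corollary \ref{cor:hyperbolic} are closed.

\begin{question}
Does Conjecture \ref{conj:MT} fail for some hyperbolic knot, or for some fibered knot?
\end{question}

We have not tried to optimize the constant $6$.

\begin{question}
What is the least systole that forces $\scl\geq\frac12$ for all non-trivial elements of a closed hyperbolic manifold group?
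\end{question}

\end{document}
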